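\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[in]{fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{pp}[thm]{}
\newtheorem{eg}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\B}{\mathscr B}
\newcommand{\X}{\mathscr X}
\newcommand{\GG}{\mathscr G}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sec}{Sec}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}

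\begin{document}

\title{Purity for torsors ramified along a divisor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Abhyankar's lemma extends a finite cover ramified along a normal crossings divisor to a root stack. We study the analogous question for torsors under a reductive group $G$ over a regular semilocal domain $R$ containing $\Q$. For a smooth divisor $\{f=0\}$ the answer is positive: every $G$-torsor over $\Frac(R)$ that is unramified at the height one primes of $R[1/f]$ extends to a root stack along $f$, and hence to $R[1/f]$. For normal crossings divisors the answer is negative, already for $\PGL_3$ in dimension three. To prove the positive result, we use torsors over $\PP^1$ to build an extension over an \'etale neighborhood of the divisor, and then enlarge this neighborhood by means of a moving lemma for trivializations.
\end{abstract}

\maketitle
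\tableofcontents

\section{The logarithmic purity question for reductive groups}

Colliot-Th\'el\`ene and Sansuc asked whether a torsor over the fraction field of a regular local ring extends over the ring once it extends in codimension one \cite[question 6.4]{CTS79}. This article concerns the version of their question in which ramification along a divisor is allowed.

\begin{question}\label{q:main}
Let $R$ be a regular semilocal domain containing $\Q$, with fraction field $K$. Let $f_1,\dots,f_r\in R$ be such that those lying in any given maximal ideal form part of a regular system of parameters there. Let $G$ be a reductive $R$-group, and let $E$ be a $G$-torsor over $K$ that extends over $R_{\mathfrak p}$ for every height one prime $\mathfrak p$ of $R[1/f_1\cdots f_r]$. Does $E$ extend, for some $m\ge1$, to the root stack
\[
\X_m:=\bigl[\Spec\bigl(R[s_1,\dots,s_r]/(s_1^m-f_1,\dots,s_r^m-f_r)\bigr)/\mu_m^r\bigr]\,?
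\]
\end{question}

Torsors over root stacks are a form of parabolic structure. The question thus asks whether the ramification of $E$ can be described by such a structure without blowing up or passing to an \'etale neighborhood. We show that this is so for a smooth divisor and that it fails in general.

\begin{thm}[Corollary \ref{cor:main}]\label{thm:A}
Question \ref{q:main} has a positive answer for $r\le1$ and every $G$. In particular, for $r=1$ and $f=f_1$,
\[
\operatorname{Im}\bigl(H^1(R[\tfrac1f],G)\to H^1(K,G)\bigr)
=\bigcap_{\operatorname{ht}\mathfrak p=1,\ f\notin\mathfrak p}
\operatorname{Im}\bigl(H^1(R_{\mathfrak p},G)\to H^1(K,G)\bigr).
\]
\end{thm}

\begin{thm}[Theorem \ref{thm:counter}]\label{thm:B}
For every odd prime $p$, Question \ref{q:main} has a negative answer for $G=\PGL_p$, $r=3$, and a three-dimensional regular local ring $R$ essentially of finite type over $\mathbb C$.
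\end{thm}

We do not decide the case $r=2$, and we do not treat positive residue characteristic. The closest earlier results are these.
\begin{enumerate}[label=(\roman*)]
\item For finite \'etale groups, the analogous statement is Abhyankar's lemma \cite[XIII, 5.2]{SGA1}. Logarithmic purity for finite flat groups is studied in \cite{Meh26}.
\item In dimension one, the statement follows from reduction to a finite subgroup \cite{CGR08}. Dimension two then follows by the reflexive hull argument of \cite[th\'eor\`eme 6.13]{CTS79}.
\item For $r=0$, purity has been proved for tori \cite{CTS79}, for orthogonal groups \cite{OP99,Pan09}, for $G_2$ \cite{CP07}, and for certain $F_4$-torsors \cite{CP13}, among other cases. It fails over nonlocal bases; see \cite{AW15}, which also has an overview. Our induction treats $r=0$ and $r=1$ together.
\item For Henselian $R$, Gille \cite{Gil24} classifies loop torsors over $R[1/f_1\cdots f_r]$. These form a special class of torsors, built from cocycles of the tame fundamental group.
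\end{enumerate}

The proof of Theorem \ref{thm:A} does not depend on the type of $G$. It has three steps.
\begin{enumerate}[label=(\arabic*)]
\item In \S\ref{sec:P1}, we extend $E$ over the root stack of an \'etale neighborhood of $\{f=0\}$. We apply the geometric method of \cite{CTO92} and \cite{FP15}, in the form given in \cite{CF25}, inside the divisor and formally in the normal direction. This yields a singular torsor over $\PP^1$, which Grothendieck's existence theorem algebraizes.
\item In \S\ref{sec:move}, we descend an extension from an \'etale neighborhood of the singular locus. The obstacle is that a generic isomorphism has poles along a divisor that need not be finite over $\Spec R$, so we move this divisor. We use the quasi-finite reembedding lemma of \cite{CF25} and an iterated form of the dilation argument of Quillen \cite{Qui76}. Dilation also plays a key role in \cite{Liu26}, and a related device of embedding a hypersurface after a perturbation appears in \cite{Ban24}.
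\item In \S\ref{sec:purity}, Noetherian induction enlarges the neighborhood to all of $\Spec R$.
\end{enumerate}
The counterexample of \S\ref{sec:counter} is independent of this proof. It rests on the classical fact that compatible two-dimensional marginals need not come from a nonnegative three-dimensional table.

\begin{pp}[\textbf{Notation and conventions}]
All rings are $\Q$-algebras. Reductive groups have connected fibers. A semilocal ring is \emph{geometric} if it is a semilocalization of a smooth $\Q$-algebra. Let $X$ be a semilocal scheme and let $W\subset X$ be a closed subset containing all closed points. An \emph{\'etale neighborhood} of $W$ is obtained from an affine \'etale $X$-scheme with a section over $W$ by semilocalizing at the closed points of that section.
\end{pp}

\section{Equivariant torsors and relative curves}\label{sec:prelim}

Restriction to a divisor replaces $G$ by centralizers that may be disconnected and may exist only \'etale locally. We therefore work with a class of stacks that is stable under this operation. Until the end of \S\ref{sec:purity}, we fix $m\ge1$ and set $\mu:=\mu_m$.

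\begin{pp}[\textbf{Reductive stacks}]\label{pp:stacks}
A \emph{reductive stack} over a ring $R$ is a quotient $\B=[Q/\GL_n]$, where $Q$ is, \'etale locally on $R$, a finite disjoint union of homogeneous spaces $\GL_n/M$, with $M$ defined over a number field and $M^\circ$ reductive. In particular, $Q$ is smooth and affine. For a reductive group $G$ over a regular $R$, the stack $\mathbf BG$ is reductive. Indeed, $G$ embeds into some $\GL_n$ by \cite[Corollary 3.2]{Tho87}, and in characteristic zero the embedding is \'etale locally conjugate to a constant one.

For $F,F'\in\B(T)$, the group $\Aut(F)$ is smooth and affine, with reductive identity component and finite \'etale component group. The scheme $\Isom(F,F')$ is an $\Aut(F)$-torsor over an open and closed subset of $T$, and is empty elsewhere. If $T$ is normal, then a generic isomorphism reduces it to a generically trivial $\Aut(F)^\circ$-torsor, since generic sections of finite \'etale covers extend.

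The stack $\B^\mu:=\underline{\Hom}(\mathbf B\mu,\B)$ is again reductive. It is $[Q'/\GL_n]$, where $Q'$ parametrizes a homomorphism $\mu\to\GL_n$ together with a fixed point in $Q$. For $Q=\GL_n/M$ over $\overline\Q$, the scheme $Q'=\GL_n\times^M\Hom(\mu,M)$ is a finite disjoint union of spaces $\GL_n/Z_M(\theta)$, and the groups $Z_M(\theta)^\circ$ are reductive.
\end{pp}

\begin{pp}[\textbf{Objects over the root stack}]\label{pp:root}
Let $R$ be regular and semilocal, and let $f\in R$ be a nonzerodivisor with $R/f$ regular, possibly zero. Set $X:=\Spec R$ and $D:=V(f)$. For an $X$-scheme $T$, set
\[
T[s]:=T\times_X\Spec\bigl(R[s]/(s^m-f)\bigr),\qquad \B_m(T):=\B([T[s]/\mu]).
\]
An object of $\B_m(T)$ is a $\mu$-equivariant vector bundle of rank $n$ on $T[s]$ with an equivariant section of the associated twist of $Q$. The stack $\B_m$ is limit preserving and agrees with $\B$ away from $D$.

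An object of $\B_m$ defined outside a closed subset of $X$ of codimension $\ge2$ extends outside one of codimension $\ge3$. Indeed, $X[s]$ is regular, so the reflexive extension of the vector bundle is locally free in codimension $2$. The section then extends because $Q$ is affine.

Let $R_D$ be the semilocalization of $R$ at the generic points of $X$ and of $D$. Let $T$ be a localization of an \'etale $X$-scheme. A \emph{model} of $E\in\B_m(R_D)$ over $T$ is an object of $\B_m(T)$ that is isomorphic to $E$ over $T\times_X\Spec R_D$.
\end{pp}

\begin{lemma}\label{lem:equiv}\hfill
\begin{enumerate}[label=\upshape(\alph*)]
\item Let $B$ be a ring with a $\mu$-action, complete for a $\mu$-stable ideal $I$, and let $P$ be a smooth affine equivariant $B$-scheme. Every equivariant section of $P$ over $B/I$ lifts to one over $B$.
\item For a smooth affine equivariant $T[s]$-scheme $P$, the functor $\Sec(P)$ of equivariant sections is a smooth affine $T$-scheme.
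\item Let $\mu$ act on a reductive group $H$ over a connected scheme $T$, trivially on $T$. If an equivariant $H$-torsor $P$ has a fixed geometric point, then $P^\mu$ is an $H^\mu$-torsor.
\end{enumerate}
\end{lemma}

\begin{proof}
In (a), we lift modulo successive powers of $I$, using smoothness and the vanishing of $H^1(\mu,-)$. In (b), $\Sec(P)$ is the $\mu$-fixed locus of the smooth affine Weil restriction of $P$. In (c), the action on $P$ is given \'etale locally by a homomorphism $\mu\to H\rtimes\mu$ that splits the projection. The $H$-conjugacy classes of such homomorphisms are open and closed, so the smooth $T$-scheme $P^\mu$ has open and closed image.
\end{proof}

For reductive groups $H_1,H_2$ over a normal Noetherian base, $\Isom(H_1,H_2)$ is an $H_1^{\mathrm{ad}}$-torsor over a disjoint union of finite \'etale schemes \cite[XXIV, \S1]{SGA3}. Its connected components are therefore smooth and affine, and (a) and (b) apply to $\mu$-stable finite unions of them.

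\begin{pp}[\textbf{Results from the literature}]\label{pp:inputs}
We will use the following statements.
\begin{enumerate}[label=(\alph*)]
\item (\cite[Proposition 2.3]{CF25}.) Let $T$ be smooth and affine of pure relative dimension $d>0$ over a Dedekind ring $\mathcal O$, and let $Y\subset T$ be a closed subscheme containing no irreducible component of a fiber. Any finite set of points of $T$ has an affine open neighborhood $T'$ with a smooth $\mathcal O$-map to an affine open of $\A^{d-1}_{\mathcal O}$ over which $Y\cap T'$ is quasi-finite. If $\mathcal O$ is a field, then $Y\cap T'$ can be made finite.
\item (\cite[Lemmas 2.6 and 2.7]{CF25}.) Let $C$ be a smooth affine relative curve over a semilocal $\Q$-algebra $A$, and let $Y\subset C$ be an $A$-quasi-finite closed subscheme. After shrinking $C$ around the closed fibers of $Y$, there is an \'etale $A$-map $\rho$ from $C$ to an affine open $V\subset\A^1_A$ that embeds $Y$ as a closed subscheme of $V$ and satisfies $\rho^{-1}(\rho(Y))=Y$.
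\item (\cite[Proposition 3.1]{CF25}.) For a reductive group $H$ over a ring $A$, pullback of $H$-torsors to $\PP^1_A$ is fully faithful. A torsor over $\PP^1_A$ that is trivial on the closed fibers lies in its essential image.
\item (\cite{RR84} with \cite[Theorem 3.5]{CF25}.) For a reductive group over a field $\kappa$ of characteristic zero, a torsor over $\PP^1_\kappa$ that is trivial at $\infty$ is trivial over $\A^1_\kappa$.
\item (\cite{FP15}.) A generically trivial torsor under a reductive group over a regular local $\Q$-algebra is trivial.
\end{enumerate}
\end{pp}

To use a relative curve, we need to make the group constant along it. The next lemma is an equivariant form of a standard step of the geometric method.

\begin{lemma}\label{lem:constant}
Let $S\to B\to S$ be maps of regular semilocal domains whose composite is the identity. Let $H_1$ be a reductive $B$-group with a $\mu$-action, and set $H_0:=H_1\otimes_BS$. There are a finite \'etale $B$-algebra $B'$, a $B$-map $B'\to S$, and an equivariant isomorphism $(H_0)_{B'}\simeq(H_1)_{B'}$ that is the identity over $S$.
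\end{lemma}

\begin{proof}
We may replace $B$ by any connected finite \'etale cover to which its $S$-point lifts. Pass to the component of $\Isom((H_0)_B,H_1)/H_0^{\mathrm{ad}}$ through the identity over $S$. The tautological point is $\mu$-invariant, since it is so over $S$. We obtain an equivariant $H_0^{\mathrm{ad}}$-torsor with a fixed point over $S$. By Lemma \ref{lem:equiv}(c), after another cover its fixed locus reduces to a torsor $P$ under the reductive $S$-group $M:=((H_0^{\mathrm{ad}})^\mu)^\circ$, trivialized over $S$. It suffices to trivialize $P$, because an element of $M(S)$ then corrects the value over $S$.

Choose a fiberwise regular semisimple element of the Lie algebra of $\Aut(P)$; this is possible because $B$ is semilocal with infinite residue fields. Its centralizer is a maximal torus, which restricts over $S$ to a maximal torus $T\subset M$. This reduces $P$ to the normalizer of $T$, compatibly with the trivialization over $S$. After another cover, $P$ reduces to a $T$-torsor that is trivial over $S$.

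The torus $T$ splits over a finite \'etale cover, so restriction and corestriction show that this torsor is killed by some $l\ge1$. It is therefore induced from a $T[l]$-torsor $\Theta$. The torsor $\Theta-(\Theta_S)_B$ induces the same $T$-torsor and is trivial over $S$. Its total space is the required cover.
\end{proof}

\section{Building a model near the divisor via torsors over $\PP^1$}\label{sec:P1}

The goal of this section is Proposition \ref{prop:near}, which turns an extension along the divisor into a model over an \'etale neighborhood of it. We begin with an equivariant case of the constancy of torsors along sections of $\PP^1$.

\begin{lemma}\label{lem:P1}
Let $O$ be a discrete valuation ring containing its residue field $\kappa$, with a $\kappa$-linear $\mu$-action. Let $H$ be a reductive $\kappa$-group with a $\mu$-action, and let $P$ be an equivariant $H$-torsor over $\PP^1_O$, where $\mu$ fixes the coordinate $t$. If $P|_{t=\infty}$ is equivariantly trivial, then so is $P|_{t=0}$.
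\end{lemma}

\begin{proof}
By Lemma \ref{lem:equiv}(c), the fixed locus of $P|_{\PP^1_\kappa}$ is an $H^\mu$-torsor, trivial at $\infty$. Since $\PP^1$ is geometrically simply connected, it reduces to a torsor under the reductive group $(H^\mu)^\circ$, still trivial at $\infty$. By \S\ref{pp:inputs}(d), $P$ is equivariantly trivial over $\A^1_\kappa$. By Lemma \ref{lem:equiv}(a), it is also equivariantly trivial over $O[[t^{-1}]]$. On the closed fiber, the two trivializations differ by an element of
\[
H(\kappa((t^{-1})))^\mu\subset H(O((t^{-1})))^\mu.
\]
Regluing $P$ at infinity by this element gives an equivariant torsor $P'$ that agrees with $P$ over $\A^1_O$, is equivariantly trivial at $\infty$, and is trivial over $\PP^1_\kappa$. By \S\ref{pp:inputs}(c), $P'$ and its equivariant structure descend to $O$. Hence $P|_{t=0}\simeq P'|_{t=\infty}$ equivariantly.
\end{proof}

\begin{prop}\label{prop:near}
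In the setting of \S\ref{pp:root}, assume that $R$ is geometric and that $f$ lies in its Jacobson radical. Set $S:=R/f$. Let $E\in\B_m(X\setminus Z)$ with $Z$ closed of codimension $\ge3$. Suppose that the object of $\B^\mu(\Frac S)$ obtained by restricting $E$ to $\{s=0\}$ extends to $\B^\mu(S)$. Then $E$ has a model over an \'etale neighborhood of $D$.
\end{prop}

\begin{proof}
Let $\widehat R$ be the $f$-adic completion. It suffices to find $F\in\B_m(\widehat R)$, an element $h\in\widehat R$ that is a nonzerodivisor modulo $f$, and an isomorphism $F\simeq E$ over $\widehat R[1/h]$. Indeed, the Henselization $R^h$ along $f$ maps regularly to $\widehat R$. By Popescu's theorem \cite[Tag 07GC]{SP}, these data descend to a smooth $R^h$-algebra. Its given $S$-point lifts to an $R^h$-point, and a limit argument gives the model. Since $\widehat R$ is a product indexed by the components of $D$, we may semilocalize to make $S$ a domain.

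\emph{The candidate $F$.} Spread everything out to a smooth affine $\Q$-scheme on which $f$ cuts out a smooth connected $\Spec S_0$, and such that the given extension is defined over $S_0$. The completion along $f$ is isomorphic to $S_0[[f]]$, compatibly with $\widehat R\simeq S[[f]]$. We lift the given extension to an equivariant object $F$ over $S_0[[s]]$: the vector bundle is pulled back from $S_0$, and the section lifts by Lemma \ref{lem:equiv}(a). If $S$ is a field, the same lemma gives $F\simeq E$ over $S[[s]]$. We may therefore assume that $\dim S>0$.

The quotient $\Isom(F,E)/\Aut(F)^\circ$ is a finite \'etale cover of the complement of $Z$ in $\Spec S_0[[s]]$. It extends across $Z$ by Zariski--Nagata purity. Its given section at the generic point of $\{s=0\}$ extends over $S_0$, and then uniquely over $S_0[[s]]$. This reduces $\Isom(F,E)$ to an equivariant $\Aut(F)^\circ$-torsor $P$. By Lemma \ref{lem:equiv}(a), $\Aut(F)^\circ$ is equivariantly isomorphic to the pullback of its restriction $H$ to $S_0$.

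Choose a nonzero $g\in S_0$ vanishing on $Z\cap\Spec S_0$ such that $P$ is equivariantly trivial over $S_0[1/g]$. It is then equivariantly trivial over $S_0[1/g][[s]]$. We need to trivialize it equivariantly over $O:=S[[s]]_{(s)}$.

\emph{A relative curve.} Apply \S\ref{pp:inputs}(a) over $\Q$ to $V(g)\subset\Spec S_0$ and base change the resulting curve to $S$. We get a smooth affine $S$-curve $C$, a section $\Delta$, and a flat map $\pi\colon C\to\Spec S_0$ such that $\pi\circ\Delta$ is the localization map and $Y:=\pi^{-1}(V(g))$ is $S$-finite. Discard the components of $C$ that miss $\Delta$, and apply Lemma \ref{lem:constant} to the semilocal ring of $C$ along $Y\cup\Delta$. After spreading out, we may assume that $\pi^*H$ is equivariantly identified with $H_S\times_SC$, by the identity along $\Delta$. The subscheme $Y$ remains finite.

By \S\ref{pp:inputs}(b), applied to $Y\cup\Delta$, we may further assume that there is an \'etale map $\rho\colon C\to\A^1_S$ that embeds $Y$, satisfies $\rho^{-1}(\rho(Y))=Y$, and sends $\Delta$ to $\{t=0\}$. Set $\widehat C:=\Spec(\Gamma(C,\mathcal O)[[s]])$. Let $j\colon U\hookrightarrow\widehat C$ be the complement of the preimage of $Z$. Then $\pi^*P$ is an equivariant $H_S$-torsor over $U$.

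\emph{Algebraization.} Write the coordinate ring of $H_S$ as a filtered union of finite projective $S$-submodules $V_i$ that are stable under $\mu$ and under left and right translations. Suitable finite sums of isotypic components will do. The coordinate algebra of $\pi^*P$ is the union of the associated vector bundles on $U$. Their direct images $\mathscr A_i$ under $j$ are coherent, since $\widehat C$ is regular and $\widehat C\setminus U$ has codimension $\ge2$. The system $(\mathscr A_i)$ carries a multiplication, an $H_S$-coaction, and a $\mu$-action. Over the formal completion of $C\setminus Y$, our trivialization identifies it with the constant system $(V_i)$.

For each $l$, \'etale excision along $\rho$ glues $\mathscr A_i/s^l$ to the constant sheaf given by $V_i$ on the complement of $\rho(Y)$ in $\PP^1_{S[s]/(s^l)}$. Grothendieck's existence theorem algebraizes the resulting coherent formal sheaves and all their structure maps. The spectrum of the colimit is an equivariant affine $\PP^1_{S[[s]]}$-scheme $P'$ with an $H_S$-action. Its pullback to $U$ is $\pi^*P$. For every affine open $\Spec B\subset\PP^1_S\setminus\rho(Y)$, its pullback to $B[[s]]$ is the trivial torsor.

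The scheme $U$ and the schemes $\Spec B[[s]]$ are flat over $\PP^1_{S[[s]]}$. The preimage of $Z$ in $C$ has codimension $\ge2$, so it misses the generic $S$-fiber. Thus $U$ and finitely many $\Spec B[[s]]$ cover the closed fiber of $\PP^1_O$. By flatness, they cover all of $\PP^1_O$. By descent, $P'$ is therefore a torsor over $\PP^1_O$. It restricts to $P_O$ at $t=0$ and is equivariantly trivial at $t=\infty$. Since $O$ contains its residue field $\Frac S$, Lemma \ref{lem:P1} applies and finishes the proof.
\end{proof}

\section{Moving the polar divisor of a trivialization}\label{sec:move}

We now descend models from \'etale neighborhoods of the singular locus. We first show that a small change of a section of $\A^1$ does not change the pullback of a Zariski locally trivial torsor. No Henselian hypothesis is needed.

\begin{lemma}\label{lem:determinacy}
Let $A$ be a Noetherian domain, let $f$ lie in its Jacobson radical, and let $\GG$ be an affine $A$-group of finite type. Let $\varphi_1,\dots,\varphi_r\in A[t]$, and let $P$ be a $\GG$-torsor over $\Omega:=\bigcup_j\{\varphi_j\ne0\}\subset\A^1_A$ that is trivial over each $\{\varphi_j\neq0\}$. Set $J:=(\varphi_1(0),\dots,\varphi_r(0))$. There is an $L\ge1$ such that, for every $\sigma\in fJ^L$, the section $t=\sigma$ maps $\Spec A\setminus V(J)$ into $\Omega$ and
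\[
P|_{t=\sigma}\simeq P|_{t=0}\qquad\text{over }\Spec A\setminus V(J).
\]
\end{lemma}

\begin{proof}
For $a\in A$, set $J_j(a):=(\varphi_1(a),\dots,\varphi_j(a))$. Fix sections $e_j$ of $P$ over $\{\varphi_j\ne0\}$, and write $e_j=e_ic_{ij}$. Fix finitely many algebra generators of $\Gamma(\GG,\mathcal O)$ that vanish at the identity. Their values at $c_{ij}(t')c_{ij}(t)^{-1}$ vanish for $t=t'$. Hence, for one $l\ge1$, all these values lie in
\begin{equation}\label{eq:den}
\frac{t'-t}{(\varphi_i(t)\varphi_i(t')\varphi_j(t)\varphi_j(t'))^l}\,A[t,t'].
\end{equation}

Set $M:=2l$. Call the passage from $a$ to $b$ a \emph{step} if $b-a\in f\varphi_j(a)^MA$ for some $j$. In this case $\varphi_j(b)$ is a unit multiple of $\varphi_j(a)$, so steps are reversible. Also, $J_r(b)=J_r(a)$ by Nakayama's lemma.

We claim that a step does not change the pullback of $P$ to $\Spec A\setminus V(J_r(a))$. We may assume that $\varphi_j(a)\ne0$. Where $\varphi_j(a)$ is invertible, use the isomorphism $e_j(a)\mapsto e_j(b)$. At any remaining point, $a$ and $b$ agree, so $\varphi_i(a)\varphi_i(b)$ is invertible there for some $i$. In terms of $e_i$, our isomorphism is $c_{ij}(b)c_{ij}(a)^{-1}$. By \eqref{eq:den}, this is regular over $A[1/\varphi_i(a)\varphi_i(b)]$, which proves the claim.

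It remains to show, by induction on $j$, that $a$ and $b$ are joined by steps whenever $b-a\in fJ_j(a)^{jM}$. The case $j=1$ holds by definition. Suppose that $b-a\in fJ_{j+1}(a)^{(j+1)M}$. Nakayama's lemma gives $J_{j+1}(a)=J_j(a)+(\varphi_{j+1}(b))$, so
\[
b-a=x+y\qquad\text{with}\quad x\in fJ_j(a)^{jM},\quad y\in f\varphi_{j+1}(b)^MA.
\]
By induction, $a$ is joined to $a+x$. A single step joins $b$ to $b-y=a+x$. Thus $L:=rM$ works.
\end{proof}

\begin{prop}\label{prop:descend}
In the setting of \S\ref{pp:root}, assume that $R$ is geometric and that $f$ lies in its Jacobson radical. Let $Z\subset X$ be closed and disjoint from $\Spec R_D$, and let $E\in\B_m(X\setminus Z)$. If $E$ has a model $F$ over an \'etale neighborhood $N=\Spec A$ of $Z\cup D$, then it has a model over $X$.
\end{prop}

\begin{proof}
We may assume that $X$ is connected. If $\dim X\le1$, then $R_D=R$, so we assume that $\dim X\ge2$.

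Any closed subscheme $Y'\subset N$ that is finite over $X$ embeds into $X$, by Nakayama's lemma. It is also the full preimage of its image: it is open and closed in that preimage, and the complement contains no closed point of $N$. In particular, we may identify $Z$ and $D$ with their preimages in $N$. It therefore suffices to find an $X$-finite closed $Y'\subset N$ that contains $Z$ and no generic point of $D$, and such that $F\simeq E$ over $N\setminus Y'$. Excision then glues $F$ and $E|_{X\setminus Y'}$ into a model over $X$.

\emph{Passing to the affine line.} Fix an isomorphism $F\simeq E$ outside a divisor $Y\subset N$ that contains $Z$ and no generic point of $D$. By \S\ref{pp:stacks}, it reduces $\Isom(F,E)$ over $(N\setminus Z)[s]$ to an equivariant torsor under $H:=\Aut(F)^\circ$. Apply $\Sec$ to this torsor and call the result $P$. Set
\[
\GG:=\Sec(H),\qquad Z_1:=Z\cup(Y\cap D).
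\]
The group $\GG$ is smooth and affine over $N$, and is reductive away from $D$. The scheme $P$ is a $\GG$-torsor outside $Z\cup D$ and a trivial torsor outside $Y$. It is therefore a torsor over $N\setminus Z_1$.

Spread these data out to a smooth affine $\Q[f]_{(f)}$-scheme $N_0$, chosen so that $Y$ contains no component of a fiber. Apply \S\ref{pp:inputs}(a) to $Y\subset N_0$ and base change to $A$. We get a smooth affine $A$-curve $C$ with a section $\Delta$ and a map $\pi\colon C\to N_0$. Here $\pi\circ\Delta$ is the localization map, $\pi^*f=f$, and $\pi^{-1}(Y)$ is $A$-quasi-finite. By Lemma \ref{lem:equiv}(b), after an \'etale base change of $C$ to which $\Delta$ lifts, the two pullbacks of $H$ to $C[s]$ are equivariantly isomorphic, by the identity along $\Delta$. So $\pi^*\GG\simeq\GG\times_AC$.

Apply \S\ref{pp:inputs}(b) to $\pi^{-1}(Y)\cup\Delta$, and translate so that $\Delta$ maps to $\{t=0\}$. Let $Z_V\subset Y_V\subset V$ be the images of $\pi^{-1}(Z_1)$ and $\pi^{-1}(Y)$. By excision, $\pi^*P$ descends to a $\GG$-torsor $P_V$ over $V\setminus Z_V$ that is trivial over $V\setminus Y_V$. The zero section meets $Z_V$ in $Z_1$ and $Y_V$ in $Y$, and $P_V|_{t=0}\simeq P$.

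The torsor $P_V$ is Zariski locally trivial along the zero section over $N\setminus Z_1$. Indeed, such a point lies either outside $Y_V$ or away from $D$, and in the second case \S\ref{pp:inputs}(e) applies. Lemma \ref{lem:determinacy}, applied to the components of $N$, gives an ideal $I\subset A$ with $V(I)=Z\cup D$ such that
\begin{equation}\label{eq:sigma}
P_V|_{t=\sigma}\simeq P\quad\text{over }N\setminus Z_1\qquad\text{for all }\sigma\in I.
\end{equation}
These sections lie in $V$, since $I$ is contained in the Jacobson radical.

\emph{Choosing the section.} By prime avoidance, there is a $g\in A[t]$ that vanishes on $Y_V$, is nonzero modulo every maximal ideal of $A$, and is such that $g(0)$ vanishes at no generic point of $D$. Choose $c\in\Q$ with $g(c)\in A^\times$. After scaling, we have
\[
g(t)=1+(t-c)q(t)\qquad\text{with }q\in A[t].
\]

Let $\overline A$ be the integral closure of $R$ in $A$. It is finite over $R$, and $A$ is its semilocalization at some of its maximal ideals. Call the other maximal ideals \emph{extraneous}. Choose $u\in\overline A\cap A^\times$ that lies in all extraneous ideals and satisfies $uq\in\overline A[t]$. Since $Z\cup D$ is finite over $X$, it is closed in $\Spec\overline A$. Hence $I\cap\overline A$ and $u^2\overline A$ are comaximal. Choose $\sigma\in I\cap\overline A$ with $\sigma\equiv c\pmod{u^2\overline A}$. Then
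\[
g(\sigma)=1+(\sigma-c)q(\sigma)\in1+u\overline A.
\]
So $Y':=\Spec(\overline A/g(\sigma))$ contains no extraneous point. It is therefore a closed subscheme of $N$, and it is finite over $X$.

Since $\sigma$ vanishes on $Z\cup D$, the subscheme $Y'$ contains $Z_1$ and no generic point of $D$. Over $N\setminus Y'$, the section $t=\sigma$ avoids $Y_V$. By \eqref{eq:sigma}, $P$ is trivial there, so $F\simeq E$ over $N\setminus Y'$.
\end{proof}

\section{Purity along a smooth divisor}\label{sec:purity}

We combine the two propositions by a double induction: on the dimension of $R$, and on the closed subset along which a model is sought.

\begin{thm}\label{thm:purity}
Let $R$ be a regular semilocal domain containing $\Q$, with fraction field $K$. Let $f\in R$ be nonzero with $R/f$ regular or zero, and let $\B$ be a reductive stack over $R$. If $E\in\B(K)$ extends to $\B_m(R_{\mathfrak p})$ for every height one prime $\mathfrak p$, then it extends to $\B_m(R)$. If $R$ is geometric, then every extension of $E$ to $\B_m(R_D)$ has a model over $R$.
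\end{thm}

\begin{proof}
By spreading out and gluing at finitely many height one primes, any extension over $R_D$ extends to $\B_m(X\setminus Z)$ for a closed $Z$ of codimension $\ge2$. We fix such an extension and still call it $E$.

\emph{The geometric case.} We induct on $d:=\dim R$, for all $f$, $m$, and $\B$ at once. For $d\le1$, the set $Z$ is empty, so let $d\ge2$.

We first arrange that $f$ lies in the Jacobson radical. Choose $f'\in R$ that is a unit at the maximal ideals containing $f$ and lies in $\mathfrak m\setminus\mathfrak m^2$ for every other maximal ideal $\mathfrak m$. Then $V(f')$ is regular and disjoint from $D$. Suppose that the pullback of $E$ to the root stack of $ff'$ has a model. The inertia along $V(f')$ acts trivially on its vector bundle generically along $V(f')$, and hence everywhere along it. The bundle and its section then descend to the root stack of $f$. We may therefore replace $f$ by $ff'$.

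Call a closed subset $W$ with $D\subset W\subset X$ \emph{good} if $E$ has a model over an \'etale neighborhood of $W$. We must show that $X$ is good. By \S\ref{pp:root}, we may assume that $Z$ has codimension $\ge3$. The restriction of $E$ to $\{s=0\}$ is then an object of $\B^\mu$ defined outside codimension $2$ in $D$. By induction, applied to $\B^\mu$ over the components of $D$ with $f=1$, its generic fiber extends over $D$. Proposition \ref{prop:near} shows that $D$ is good.

Suppose that some $W$ is not good, and choose it minimal. Pick $w\in W\setminus D$. This point is not closed in $X$, so the semilocal ring at $w$ and the generic points of $D$ has dimension $<d$. By induction and spreading out, $E$ has a model $E_1$ over $X\setminus Z'$, where $Z'$ is closed, is disjoint from $\Spec R_D$, and does not contain $w$.

The set $W_1:=(Z'\cup D)\cap W$ is strictly smaller than $W$. So $E$ has a model over an \'etale neighborhood $N$ of $W_1$. In the Henselization of $X$ along $W$, the preimage of $Z'\cup D$ is Henselian along $W_1$. The section of $N$ over $W_1$ therefore extends over this preimage. By a limit argument, it extends over the preimage of $Z'\cup D$ in some \'etale neighborhood $X'$ of $W$. Proposition \ref{prop:descend}, applied to $E_1$ on $X'$, now gives a model over $X'$. Thus $W$ is good, a contradiction.

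\emph{The general case.} Choose coprime $a,b$ in the factorial ring $R$ with $Z\subset V(a,b)$. By Popescu's theorem, $R$ is a filtered colimit of geometric domains $R_i$, which we take to be semilocalized at the preimages of the maximal ideals of $R$. For large $i$, the elements $f,a,b$, the stack $\B$, and the restriction of $E$ to $X\setminus V(a,b)$ descend to $R_i$.

A common factor of $a$ and $b$ in $R_i$ becomes a unit in $R$, so it is a unit. Hence $V(a,b)\subset\Spec R_i$ has codimension $\ge2$. Similarly, $f$ does not lie in the square of any maximal ideal of $R_i$, so $R_i/f$ is regular or zero. The geometric case gives an $F\in\B_m(R_i)$ that is generically isomorphic to $E$. The image of $\Spec K$ in $\Spec R_i$ lies outside $V(f)\cup V(a,b)$. By \S\ref{pp:stacks} and \S\ref{pp:inputs}(e), $F$ and $E$ are isomorphic over the local ring at that point. So $F_K\simeq E_K$.
\end{proof}

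\begin{cor}\label{cor:main}
Let $R$ and $f$ be as in Theorem \ref{thm:purity}, and let $G$ be a reductive $R$-group. Suppose that a $G$-torsor over $K$ extends over $R_{\mathfrak p}$ for every height one prime $\mathfrak p$ of $R[1/f]$. Then it extends to $[X[s]/\mu_m]$ for some $m$, and in particular to $R[1/f]$.
\end{cor}

\begin{proof}
The radical of $G$ is isotrivial because $R$ is normal. So, by \cite[Theorem 1.1]{CGR08}, there is a finite \'etale $R_D$-subgroup $\Gamma\subset G_{R_D}$ for which $H^1(K,\Gamma)\to H^1(K,G)$ is surjective. By Abhyankar's lemma, a $\Gamma$-torsor over $K$ becomes unramified over $R_D$ after adjoining a suitable root $f^{1/m}$. Its extension is unique, and hence $\mu_m$-equivariant. Thus our $G$-torsor extends to $(\mathbf BG)_m(R_D)$, and Theorem \ref{thm:purity} applies.
\end{proof}

\begin{eg}
Let $R$ be local with $f\in\mathfrak m\setminus\mathfrak m^2$. Let $q$ be a nondegenerate quadratic form of rank $n$ over $K$ with good reduction at the height one primes of $R[1/f]$. Diagonalizing $q$ shows that Theorem \ref{thm:purity} applies with $\B=\mathbf B\mathrm O_n$ and $m=2$. The resulting equivariant form over $R[\sqrt f]$ has an orthogonal basis of $\mu_2$-eigenvectors. Hence
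\[
q\simeq\langle a_1,\dots,a_l\rangle\perp f\langle a_{l+1},\dots,a_n\rangle\qquad\text{with }a_i\in R^\times.
\]
\end{eg}

\section{Failure of purity along three branches}\label{sec:counter}

A vector bundle on the root stack of three branches has a multiset of characters at the closed point. Galois symmetry along each coordinate axis constrains one projection of this multiset. We arrange three constraints that cannot be met in rank $p$, although they can be met in ranks $p^3$ and $p^3+p$.

\begin{thm}\label{thm:counter}
Let $p$ be an odd prime. There are a regular local ring $R$, essentially of finite type over $\mathbb C$ and with regular system of parameters $x,y,z$, and a central simple algebra of degree $p$ over $K:=\Frac R$ with the following properties. The algebra extends to an Azumaya algebra at every height one prime of $R[1/xyz]$. For no $m$ does it extend to an Azumaya algebra over the root stack $\X_m$ of $x,y,z$.
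\end{thm}

\begin{proof}
Set $R_0:=\mathbb C[x,y,z]_{(x,y,z)}$ and
\[
u_1:=(1+y)(1+z),\qquad u_2:=(1+x)(1+z),\qquad u_3:=(1+x)/(1+y).
\]
For an $R_0$-algebra $R$, let $\widetilde R:=R[u_1^{1/p},u_2^{1/p},u_3^{1/p}]$. After fixing a primitive $p$-th root of unity, this is a torsor under $\Lambda:=\F_p^3$. Let $o$ be its section over $R/(x,y,z)$ on which all three roots equal $1$.

\emph{Twisted bundles.} For $p\mid m$, the ring $B_m:=\widetilde R[x^{1/m},y^{1/m},z^{1/m}]$ is graded by $(\frac1m\Z/\Z)^3$. A \emph{twisted bundle} is a graded finite projective $B_m$-module with a semilinear $\Lambda$-action in which $\lambda$ shifts degrees by $\lambda/p$. On $\X_m=[\Spec B_m/(\Lambda\times\mu_m^3)]$, these are the vector bundles twisted by the class $\alpha_m\in H^2(\X_m,\mathbb G_m)$ of the corresponding Heisenberg extension of $\Lambda\times\mu_m^3$. The classes $\alpha_m$ are compatible under pullback.

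The \emph{type} of a twisted bundle is the graded rank of its restriction to $o$ modulo $x^{1/m},y^{1/m},z^{1/m}$. Similarly, reduce the bundle modulo $x^{1/m},y^{1/m}$ and keep only the first two coordinates of the grading. The graded rank over $(\widetilde R/(x,y))[z^{1/m}]$ is its \emph{$(x,y)$-type}. This is locally constant on $\Spec\widetilde R/(x,y)$. At $o$ it is the marginal of the type, obtained by summing over the third coordinate. The element $\lambda$ translates it by $(\lambda_1,\lambda_2)/p$. We define the $(y,z)$-type and the $(x,z)$-type in the same way.

The preimages in $\Spec\widetilde R_0$ of the axes $V(x,y)$, $V(y,z)$, $V(x,z)$ each have one component through $o$. These components are given by adjoining a $p$-th root of $1+z$, $1+x$, $1+y$, respectively. Their stabilizers in $\Lambda$ are generated by
\begin{equation}\label{eq:stab}
(1,1,0),\qquad(0,1,1),\qquad(1,0,-1).
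\end{equation}

\emph{The ring $R$.} Take $m=p$ and identify the grading group with $\F_p^3$. Write $[\,\cdot\,]$ for an indicator function, and set
\begin{align*}
\nu(a,b,c):={}&1+[a=b,\ c=0]+[b=c,\ a=0]+[a=-c,\ b=0]\\
&-[b=c=0]-[a=c=0]-[a=b=0]+p\,[a=b=c=0].
\end{align*}
Then $0\le\nu\le p+1$. The three marginals of $\nu$ are
\[
p+[a=b],\qquad p+[b=c],\qquad p+[a=-c].
\]
They are invariant under the respective elements of \eqref{eq:stab}, and the total mass of $\nu$ is $p^3+p$.

The sum of all shifts of $B_p$ is a twisted bundle $P$ over $R_0$, of rank $p^3$ and constant type $1$. Let $Y$ be the $R_0$-scheme of twisted subbundles of $P^{\oplus(p+1)}$. Over $\widetilde R_0$ it is the scheme of graded direct summands of a graded projective module. This is the $\mu_p^3$-fixed locus in a Weil restriction of Grassmannians, so $Y$ is smooth. In a geometric fiber over the origin, or over a point of an axis, the summands of any fixed type of the relevant kind form one orbit of the group of graded automorphisms. This group is the unit group of a finite-dimensional algebra, so the orbit is connected.

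Let $R$ be the local ring of $Y$ at the generic point of the component of type $\nu$ in the closed fiber. It is regular, with regular system of parameters $x,y,z$.

We claim that the three degree $p$ covers of the axes described above stay connected over $R$. Let $\widetilde L\to L$ be one of them. Consider the open and closed part of $Y_{\widetilde L}$ whose type is the corresponding marginal of $\nu$. It is smooth over $\widetilde L$ with connected generic fiber, so it is irreducible. It is stable under the Galois group of $\widetilde L/L$, because the marginal is invariant. It is therefore the full preimage of the component of $Y_L$ through the closed point of $\Spec R$. This proves the claim.

\emph{The algebra.} Over $R$ there are twisted bundles of ranks $p^3$ and $p^3+p$, namely $P$ and the universal subbundle. The index of $\alpha_p|_K$ divides both ranks, so it divides $p$. Let $\mathcal A$ be the central simple $K$-algebra of degree $p$ in this class. The class is unramified on $R[1/xyz]$, so the maximal orders of $\mathcal A$ at the height one primes of that ring are Azumaya.

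Suppose that $\mathcal A$ extends over some $\X_m$. We may assume that $p\mid m$. Since $\X_m$ is regular, $H^2(\X_m,\mathbb G_m)\to H^2(K,\mathbb G_m)$ is injective \cite[Proposition 2.5]{AM20}. The extension therefore has class $\alpha_m$, and so comes from a twisted bundle of rank $p$. The type of this bundle is a multiset $\Sigma$ of $p$ elements of $(\Q/\Z)^3$.

By the claim and \eqref{eq:stab}, the projections of $\Sigma$ to the coordinates $(1,2)$, $(2,3)$, $(1,3)$ are invariant under translation by $(\frac1p,\frac1p)$, $(\frac1p,\frac1p)$, $(\frac1p,-\frac1p)$, respectively. Each projection has $p$ elements, so it is a single orbit. Choose two elements of $\Sigma$ whose first coordinates differ by $\frac1p$. By the first two projections, their third coordinates differ by $\frac1p$. By the last projection, they differ by $-\frac1p$. This is impossible for odd $p$.
\end{proof}

\begin{rem}
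The $u_i$ are $p$-th powers in the Henselization of $R$, so $\mathcal A$ splits over the fraction field of the Henselization. What fails for three branches is thus the passage from an \'etale neighborhood to the ring itself, which \S\S\ref{sec:move}--\ref{sec:purity} provide for a smooth divisor.
\end{rem}

\begin{thebibliography}{CGR08}

\bibitem[AM20]{AM20} B. Antieau and L. Meier, \emph{The Brauer group of the moduli stack of elliptic curves}, Algebra Number Theory \textbf{14} (2020).

\bibitem[AW15]{AW15} B. Antieau and B. Williams, \emph{Topology and purity for torsors}, Doc. Math. \textbf{20} (2015).

\bibitem[Ban24]{Ban24} J. Banecki, \emph{Retract rational varieties are uniformly retract rational}, arXiv:2411.17892.

\bibitem[\v CF25]{CF25} K. \v Cesnavi\v cius and R. Fedorov, \emph{Unramified Grothendieck--Serre for isotropic groups} (2025); arXiv preprint, November 2023.

\bibitem[CGR08]{CGR08} V. Chernousov, P. Gille, and Z. Reichstein, \emph{Reduction of structure for torsors over semilocal rings}, Manuscripta Math. \textbf{126} (2008).

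\bibitem[CP07]{CP07} V. Chernousov and I. Panin, \emph{Purity of $G_2$-torsors}, C. R. Math. Acad. Sci. Paris \textbf{345} (2007).

\bibitem[CP13]{CP13} V. Chernousov and I. Panin, \emph{Purity for Pfister forms and $F_4$-torsors with trivial $g_3$ invariant}, J. reine angew. Math. \textbf{685} (2013).

\bibitem[CTO92]{CTO92} J.-L. Colliot-Th\'el\`ene and M. Ojanguren, \emph{Espaces principaux homog\`enes localement triviaux}, Publ. Math. IH\'ES \textbf{75} (1992).

\bibitem[CTS79]{CTS79} J.-L. Colliot-Th\'el\`ene and J.-J. Sansuc, \emph{Fibr\'es quadratiques et composantes connexes r\'eelles}, Math. Ann. \textbf{244} (1979).

\bibitem[FP15]{FP15} R. Fedorov and I. Panin, \emph{A proof of the Grothendieck--Serre conjecture on principal bundles over regular local rings containing infinite fields}, Publ. Math. IH\'ES \textbf{122} (2015).

\bibitem[Gil24]{Gil24} P. Gille, \emph{Loop torsors and Abhyankar's lemma}, arXiv:2406.16435.

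\bibitem[Liu26]{Liu26} F. Liu, \emph{The unramified Grothendieck--Serre conjecture}, arXiv:2609.20015.

\bibitem[Meh26]{Meh26} S. Mehidi, \emph{Log purity, torsors on root stacks and log Nori fundamental group}, arXiv:2603.23697.

\bibitem[OP99]{OP99} M. Ojanguren and I. Panin, \emph{A purity theorem for the Witt group}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{32} (1999).

\bibitem[Pan09]{Pan09} I. Panin, \emph{Rationally isotropic quadratic spaces are locally isotropic}, Invent. Math. \textbf{176} (2009).

\bibitem[Qui76]{Qui76} D. Quillen, \emph{Projective modules over polynomial rings}, Invent. Math. \textbf{36} (1976).

\bibitem[RR84]{RR84} M. S. Raghunathan and A. Ramanathan, \emph{Principal bundles on the affine line}, Proc. Indian Acad. Sci. Math. Sci. \textbf{93} (1984).

\bibitem[SGA1]{SGA1} A. Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental}, Lecture Notes in Math. \textbf{224}.

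\bibitem[SGA3]{SGA3} M. Demazure and A. Grothendieck, \emph{Sch\'emas en groupes}, Lecture Notes in Math. \textbf{151}--\textbf{153}.

\bibitem[SP]{SP} \emph{The Stacks Project}.

\bibitem[Tho87]{Tho87} R. W. Thomason, \emph{Equivariant resolution, linearization, and Hilbert's fourteenth problem over arbitrary base schemes}, Adv. Math. \textbf{65} (1987).

\end{thebibliography}

\end{document}
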